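\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Mb}{\overline{M}_{0,n}}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\Sy}{\mathcal S}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\numberwithin{equation}{section}

\title[Fibonacci representations on eight and nine anyons]{Fibonacci representations on eight and nine anyons: kernel, thinness and leakage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
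Using the Hodge grading of a Galois conjugate, we show that the Fibonacci representations of the spheres with eight and nine marked points have thin image, and kernel generated by the fifth powers of Dehn twists. We determine the stabilizers of the computational subspaces and deduce that no braid entangles two four-anyon qubits, or three three-anyon qubits, without leakage. The main tool is a Torelli theorem for complex variations of Hodge structure with four levels.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Freedman, Larsen and Wang \cite{FLW} proved that braiding Fibonacci anyons produces a dense subgroup of the projective unitary group of their state space. Every quantum gate can therefore be approximated by a braid. Density does not tell which gates are realized exactly, nor which braids act trivially.

The first question matters because qubits fill only part of the state space. Two qubits made of four anyons each span a $4$-dimensional subspace of a $13$-dimensional space, and a braid is called \emph{leakage-free} if it preserves this subspace. No leakage-free entangling braid is known. Bigelow and Levaillant \cite{BL} obtain an exact entangling gate in this encoding by allowing measurements. For two qubits of three anyons each, Cui, Tian, Vasquez, Wang and Wong \cite{CTVWW} conjectured that no such braid exists, and checked words of length at most seven. See also \cite{AS,BAAMV}, and \cite{FM}, where the question is recorded as open.

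The second question belongs to the theory of quantum representations of mapping class groups. These factor through the quotients by powers of Dehn twists \cite{Fu} and take values in arithmetic groups \cite{GM}. One would like to know whether there are further relations, and whether the image has finite index or is \emph{thin}, that is, Zariski dense of infinite index. Deroin and March\'e \cite{DMa} showed that five Fibonacci representations are holonomies of complex hyperbolic structures. In genus zero these are the cases of four and five marked points, which go back to Deligne and Mostow \cite{DMo}. From six points on, the symmetric space has larger dimension than the moduli space, so no uniformization by it is possible.

We use instead the Hodge structures on conformal blocks constructed by Godfard \cite{Go1,Go2}; see also \cite{BFM}. They have at most three levels for up to seven marked points, and four levels for eight and nine. The main step is a sharp bound on the Higgs field between the last two levels. It lets us thicken the moduli space to a complete spacelike manifold of maximal dimension, and so retract the symmetric space onto a cover of the moduli space.

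\begin{thm*}
Let $6\le n\le 9$, and let $\rho_n$ be the projective Fibonacci representation of the mapping class group of the sphere with $n$ marked points.
\begin{itemize}
\item The kernel of $\rho_n$ is generated by the fifth powers of Dehn twists.
\item The image of $\rho_n$ is thin. For $n=8$ and $n=9$ the ambient arithmetic groups are cocompact lattices in $\PU(7,6)$ and $\PU(11,10)$.
\item No leakage-free braid entangles two four-anyon qubits, or three three-anyon qubits of trivial total charge, or two three-anyon qubits of either total charge.
\end{itemize}
\end{thm*}

The cases $n\le7$, which contain the six-anyon conjecture of \cite{CTVWW}, do not need the bound on the Higgs field. We prove nothing about kernels or leakage for $n\geq10$; see Remark \ref{rem:five}.

Two ingredients adapt known ideas. The observation that a complete spacelike submanifold of maximal dimension is a graph is used by Mess \cite{Me} in anti-de Sitter space, and together with Higgs bundles by Collier, Tholozan and Toulisse \cite{CTT}. Our bound starts from the maximum principle behind the Schwarz lemma \cite{Ya}. The closest Torelli theorem that we know of in the literature is that of Filip \cite{Fi}, for real variations of weight three and rank four over a curve. Here the base has any dimension and no real structure is assumed.

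The first section recalls the Fibonacci representations, and the second describes the manifold on which the quotient by fifth powers of twists acts. In the third section we show that the first Kodaira--Spencer map is an isomorphism for every $n$. The fourth section, which is independent of the Fibonacci theory, contains the Torelli theorem. The last section deduces the theorem above.

\section{Fibonacci representations}

Throughout, $n\ge5$ and $d=n-3$.

\subsection{Mapping class groups}

Let $\Mod_n$ be the mapping class group of the sphere with $n$ marked points, and let $\PMod_n$ be the subgroup fixing each point. A \emph{curve} is an isotopy class of essential simple closed curves, and $T_\gamma$ is the Dehn twist about $\gamma$. These twists generate $\PMod_n$. We write $N_n$ for the normal subgroup of $\Mod_n$ generated by all the $T_\gamma^5$.

A \emph{multicurve} is a set of disjoint curves. A \emph{pants decomposition} is a multicurve with $d$ elements. Any two pants decompositions are connected by moves that replace one curve at a time \cite{HT}. The \emph{chain} is the pants decomposition $\{\gamma_1,\dots,\gamma_d\}$ in which $\gamma_i$ surrounds the first $i+1$ points.

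\subsection{The representations}

The Fibonacci modular functor has two charges, $\mathbf 1$ and $\tau$, and depends on a primitive fifth root of unity $\zeta$. Giving every marked point the charge $\tau$ yields a representation
$$\rho_n:\Mod_n\longrightarrow\PGL(V_n)$$
defined over $\Q(\zeta)$. The four choices of $\zeta$ give Galois conjugate representations. We use the following standard properties; see \cite{BHMV,BK} and \cite[Section 1]{DMa}.

\begin{itemize}
\item[(F1)] The element $\rho_n(T_\gamma)$ has a diagonalizable representative $t_\gamma$, with eigenvalue $1$ where $\gamma$ has charge $\tau$ and eigenvalue $\zeta$ where it has charge $\mathbf 1$. These operators commute for disjoint curves, and $\rho_n(f)t_\gamma\rho_n(f)^{-1}=t_{f(\gamma)}$.
\end{itemize}
In particular $N_n\subset\ker\rho_n$. For a multicurve $\mu$ and a subset $c\subset\mu$, let $V(\mu,c)$ be the subspace on which $t_\gamma=\zeta$ for $\gamma\in c$ and $t_\gamma=1$ for $\gamma\in\mu\setminus c$.

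\begin{itemize}
\item[(F2)] We have $V(\mu,c)\cong\bigotimes_Y V_{m(Y)}$. Here $Y$ runs over the pieces cut out by $\mu$, and $m(Y)$ counts the marked points of $Y$ together with its boundary curves not in $c$. The spaces $V_0,\dots,V_4$ have dimensions $1,0,1,1,2$. A mapping class preserving $\mu$ and $c$ acts by permuting the factors as it permutes the pieces, and by the representations $\rho_{m(Y)}$ on the factors.
\item[(F3)] The space $V_4$ is irreducible under $\PMod_4$. For $\zeta=e^{\pm2\pi i/5}$ its invariant Hermitian form is indefinite.
\item[(F4)] The representation $\rho_n$ preserves a nondegenerate Hermitian form over $\Q(\zeta)$, and $\rho_n(\PMod_n)$ preserves a $\Z[\zeta]$-lattice \cite{GM}. For $\zeta=e^{\pm4\pi i/5}$ the form is definite, and the image is dense in $\PU(V_n)$ \cite{FLW}.
\end{itemize}

The definite case describes Fibonacci anyons. The braid group $B_m$ acts on $m$ anyons of total charge $\mathbf 1$ through $B_m\to\Mod_m$ and $\rho_m$. It acts on $m$ anyons of total charge $\tau$ through $B_m\to\Mod_{m+1}$ and $\rho_{m+1}$.

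Let $P$ be a pants decomposition. By (F2), $V(P,c)$ is a line if no pair of pants has exactly two boundary curves in $c$, and is zero otherwise. In the first case we call $c$ \emph{admissible}. The empty set and the singletons are always admissible. For the chain, the admissible sets are those without two consecutive curves.

Let $\mu$ be a multicurve with $d-1$ elements. It cuts out one four-holed sphere, and we write $\partial\mu\subset\mu$ for the set of curves bounding this piece. A nonzero $V(\mu,c)$ is a copy of $V_4$ if $c\cap\partial\mu=\emptyset$, and is a line otherwise.

\begin{lem}\label{lem:irr}
The operators $t_\gamma$ act irreducibly on $V_n$.
\end{lem}

\begin{proof}
Let $P$ be the chain. An invariant subspace is a sum of lines $V(P,c)$. If $c$ is admissible and $\gamma\in c$, then
$$V(P,c\setminus\gamma)\oplus V(P,c)=V(P\setminus\gamma,c\setminus\gamma)$$
is a copy of $V_4$. By (F3) the subspace contains both lines or neither. Every admissible set is connected to $\emptyset$ by such steps.
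\end{proof}

\section{The twisted moduli space}

\subsection{The manifold $X_n$}

Let $\Tb$ be the augmented Teichm\"uller space of the sphere with $n$ marked points, so that $\Tb/\PMod_n=\Mb$. Set
$$X_n=\Tb/N_n .$$
This is the universal cover of the orbifold obtained from $\Mb$ by giving order five to every boundary divisor; see \cite{EF,DMa}.

For a multicurve $\mu$, let $\Tb_\mu\subset\Tb$ be the connected subset on which at least the curves of $\mu$ are pinched, and let $X_\mu$ be its image in $X_n$. If $P$ is a pants decomposition, $X_P$ is a single point $x_P$. Let $A_\mu\subset\Mod_n/N_n$ be generated by the $T_\gamma$ with $\gamma\in\mu$.

\begin{lem}\label{lem:X}
\hfill
\begin{itemize}
\item[(i)] The space $X_n$ is a connected complex manifold of dimension $d$. The group $\Mod_n/N_n$ acts on it holomorphically, properly, cocompactly and faithfully.
\item[(ii)] The set $X_\mu$ is a connected component of the fixed set of $A_\mu$. Its stabilizer in $\Mod_n$ is $N_n\cdot\Stab(\mu)$.
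\end{itemize}
\end{lem}

\begin{proof}
Take a point of $\Tb$ that pinches exactly the multicurve $\nu$. Its stabilizer in $\PMod_n$ is the twist group $\Z^\nu$. The quotient of a suitable neighbourhood by $\Z^\nu$ is a chart of $\Mb$, with one plumbing coordinate for each $\gamma\in\nu$ \cite{HK}.

Since $\emptyset$ and the singletons are admissible, $\rho_n$ is injective on $(\Z/5)^\nu$. Hence $N_n\cap\Z^\nu=5\Z^\nu$. We therefore get a chart of $X_n$ by replacing each plumbing coordinate by a fifth root $w_\gamma$, and $X_n\to\Mb$ is a Galois orbifold covering. An element acting trivially on $X_n$ agrees with an element of $N_n$ on an open subset of Teichm\"uller space. The two are then equal, because $\Mod_n$ acts faithfully for $n\geq5$. This proves (i).

If $\mu\subset\nu$, the fixed set of $A_\mu$ in the chart is given by $w_\gamma=0$ for $\gamma\in\mu$. So $X_\mu$ is open in the fixed set. It is closed because a small neighbourhood of the given point of $\Tb$ meets only the finitely many $\Tb_{\mu'}$ with $\mu'\subset\nu$. Finally, if $fX_\mu=X_\mu$, applying $f$ to a point that pinches exactly $\mu$ shows that $f(\mu)\in N_n\cdot\mu$.
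\end{proof}

The twist $T_\gamma$ multiplies $w_\gamma$ by $e^{2\pi i/5}$ or by $e^{-2\pi i/5}$, depending only on the sign convention for twists. \emph{From now on, $\zeta$ is this number.}

\subsection{One-dimensional strata}\label{sec:deg}

Let $\mu$ have $d-1$ elements. The quotient of $X_\mu$ by its stabilizer in $\PMod_n$ is a boundary curve $C_\mu\cong\overline M_{0,4}$ of $\Mb$. The quotient map ramifies to order five over three points, whose preimages are the $x_P$ with $P\supset\mu$. The classes of the curves $C_\mu$ span $H_2(\Mb;\Q)$ \cite{Ke}.

If a Hermitian holomorphic line bundle on $X_\mu$ has invariant Chern form, its \emph{degree} is the integral of this form over $C_\mu$. For an equivariant bundle with an invariant metric, the degree counts the zeros over $C_\mu$ of any nonzero invariant holomorphic section. A simple zero at a point $x_P$ counts for $1/5$.

Under $A_\mu$ the tangent bundle splits into line bundles with distinct characters:
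\begin{equation}\label{eq:split}
TX_n|_{X_\mu}=TX_\mu\oplus\bigoplus_{\delta\in\mu}\mathcal N_\delta .
\end{equation}
The fifth power of $\mathcal N_\delta$ is pulled back from the normal bundle of a boundary divisor of $\Mb$. That bundle is the product of the two tangent lines at the node. The tangent line at a marked point has degree $-1$ on $\overline M_{0,4}$. Therefore
\begin{equation}\label{eq:deg}
\deg TX_\mu=2-3\cdot\frac45=-\frac25,
\qquad
\deg\mathcal N_\delta=
\begin{cases}-1/5&\text{if }\delta\in\partial\mu,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\section{The Hodge grading}

\subsection{Variations of Hodge structure}

Let $X$ be a connected complex manifold, and let $V$ be a vector space with a nondegenerate Hermitian form $h$. A polarized complex variation of Hodge structure, or \emph{variation} for short, is a smooth $h$-orthogonal decomposition
$$X\times V=\bigoplus_k H^k$$
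with the following two properties.
\begin{itemize}
\item The form $(-1)^kh$ is positive on $H^k$. These forms add up to the \emph{Hodge metric} $\langle\ ,\ \rangle$, with norm $|\cdot|$.
\item The trivial connection equals $D+\theta+\theta^*$. Here $D$ preserves each $H^k$, the \emph{Higgs field} $\theta$ is a $(1,0)$-form with values in $\bigoplus\Hom(H^k,H^{k+1})$, and $\theta^*$ is its adjoint for the Hodge metric.
\end{itemize}
We call $k$ the \emph{level}. All levels may be shifted by the same integer, changing the sign of $h$ if necessary.

Flatness has the following well-known consequences \cite{Si}. The connection $D$ is the Chern connection of a holomorphic structure on $H^k$. The field $\theta$ is holomorphic, and $\theta_\xi\theta_\eta=\theta_\eta\theta_\xi$ for tangent vectors $\xi,\eta$ of type $(1,0)$. If $s$ is a holomorphic section of $H^k$ with $|s|=1$ and $Ds=0$ at a point, then at that point
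\begin{equation}\label{eq:curv}
\partial_\xi\bar\partial_\xi\log|s|^2=|\theta_\xi^*s|^2-|\theta_\xi s|^2 .
\end{equation}

Godfard \cite[Theorem 3.21]{Go2} proved that the conformal blocks of every complex modular functor carry polarizable variations over the compact moduli stacks of twisted curves, compatibly with gluing and with permutations of the points. We need only the following consequence.

\begin{prop}\label{prop:exist}
There is a variation on $X_n\times V_n$ with $H^k_{fx}=\rho_n(f)H^k_x$ for all $f\in\Mod_n$. Its form $h$ is a real multiple of the form in \textup{(F4)}.
\end{prop}

\begin{proof}
The inertia that the stack of twisted curves has in addition to that of our orbifold acts on $V_n$ by scalars. So the Hodge flag descends to $X_n$, and it is equivariant. The polarization is preserved by every $t_\gamma$. By Lemma \ref{lem:irr}, such a form is unique up to a real scalar.
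\end{proof}

The group $A_\mu$ fixes $X_\mu$ pointwise, so it preserves the grading at every point of $X_\mu$. Thus, over $X_\mu$, the variation is the orthogonal sum of variations on the spaces $V(\mu,c)$. In particular each line $V(P,c)$ lies in a single level at $x_P$, which we denote by $\ell_P(c)$.

\subsection{Levels}

\begin{lem}\label{lem:rank2}
Let $\mu$ have $d-1$ elements and suppose that $\dim V(\mu,c)=2$. Over $X_\mu$ we have $V(\mu,c)=L\oplus L'$, where $L$ and $L'$ are line bundles of levels $k$ and $k+1$ for some $k$. Moreover:
\begin{itemize}
\item[(i)] the map $\theta:TX_\mu\to\Hom(L,L')$ is an isomorphism, and $\deg L=1/5$;
\item[(ii)] if $P=\mu\cup\{\gamma\}$ is a pants decomposition, then $\ell_P(c)=k$ and $\ell_P(c\cup\{\gamma\})=k+1$.
\end{itemize}
\end{lem}

\begin{proof}
By (F3), $h$ is indefinite on $V(\mu,c)$, so two levels occur. If $\theta$ vanished along $X_\mu$ on this space, the two lines would be constant and invariant, contradicting irreducibility. So the levels are consecutive and $\theta\neq0$.

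By \eqref{eq:curv}, $\deg L=-\deg L'>0$. By \eqref{eq:deg}, the zeros of $\theta$ have total weight $2/5-2\deg L$, which is less than $2/5$. A zero can therefore only be a simple zero at a point $x_P$, with $P=\mu\cup\{\gamma\}$.

Suppose that $\theta$ vanishes to order $j\in\{0,1\}$ at $x_P$. By equivariance, $T_\gamma$ acts on the fibre of $\Hom(L,L')$ by $\zeta^{j+1}$. On the other hand, it acts by $\zeta$ if $L=V(P,c)$ at $x_P$, and by $\zeta^{-1}$ if $L=V(P,c\cup\{\gamma\})$. So $j=0$ and $L=V(P,c)$ at $x_P$. Both claims follow.
\end{proof}

The ranks in the next lemma were also computed in \cite{Go2}.

\begin{lem}\label{lem:levels}
After a shift of the levels, $H^k=0$ for $k<0$, and $H^k$ has rank $\binom{n-2-k}{k}$ for $0\leq k\le (n-2)/2$ and vanishes for larger $k$. For every pants decomposition $P$,
$$H^0_{x_P}=V(P,\emptyset),\qquad H^1_{x_P}=\bigoplus_{\gamma\in P}V(P,\{\gamma\}).$$
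\end{lem}

\begin{proof}
By Lemma \ref{lem:rank2} with $c=\emptyset$, the level $\ell_P(\emptyset)$ does not change when one curve of $P$ is replaced. It is therefore independent of $P$, and we shift it to $0$. The same lemma gives $\ell_P(\{\gamma\})=1$.

For the chain, adding one curve at a time gives $\ell_P(c)=|c|$ for every admissible $c$. There are $\binom{d+1-k}{k}$ admissible sets with $k$ elements, which gives the ranks. In particular $H^0$ and $H^1$ have ranks $1$ and $d$, and the two equalities follow.
\end{proof}

The cases of interest are the following, where $(p,q)$ is the signature of $h$.
$$\begin{array}{c|c|c}
n&\text{ranks of }H^0,H^1,H^2,H^3&(p,q)\\ \hline
6&1,\ 3,\ 1,\ 0&(2,3)\\
7&1,\ 4,\ 3,\ 0&(4,4)\\
8&1,\ 5,\ 6,\ 1&(7,6)\\
9&1,\ 6,\ 10,\ 4&(11,10)
\end{array}$$

\subsection{The Kodaira--Spencer map}

\begin{prop}\label{prop:KS}
For every $n\geq5$, the map $\kappa:TX_n\to\Hom(H^0,H^1)$ given by $\theta$ is an isomorphism.
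\end{prop}

\begin{proof}
Let $\mu$ have $d-1$ elements. We first work over $X_\mu$. By Lemmas \ref{lem:rank2} and \ref{lem:levels},
$$V(\mu,\emptyset)=H^0\oplus L',\qquad H^1=L'\oplus\bigoplus_{\delta\in\mu}L_\delta,$$
where $L_\delta=H^1\cap V(\mu,\{\delta\})$ is a line bundle. Being $A_\mu$-equivariant, $\kappa$ is diagonal with respect to \eqref{eq:split}. Its component on $TX_\mu$ is an isomorphism by Lemma \ref{lem:rank2}. The other components are maps
$$\kappa_\delta:\mathcal N_\delta\longrightarrow\Hom(H^0,L_\delta).$$

At a point $x_P$ of $X_\mu$, the line $\mathcal N_\delta$ is tangent to $X_{P\setminus\delta}$. So $\kappa_\delta$ is nonzero there, by Lemma \ref{lem:rank2} applied to $P\setminus\delta$.

We have $\deg H^0=1/5$. If $\delta\in\partial\mu$, then $L_\delta=V(\mu,\{\delta\})$ is a constant line and has degree $0$. Otherwise $V(\mu,\{\delta\})$ has dimension two and $L_\delta$ is its summand of lower level, of degree $1/5$. By \eqref{eq:deg}, the source and the target of $\kappa_\delta$ have the same degree in both cases. Hence $\kappa_\delta$ has no zero, and $\kappa$ is an isomorphism along $X_\mu$.

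It follows that the zero set of $\det\kappa$ is the preimage of a hypersurface $R\subset\Mb$, possibly empty, which misses every $C_\mu$. These curves span $H_2(\Mb;\Q)$, so $R$ is numerically trivial. Since $\Mb$ is projective, $R$ is empty.
\end{proof}

\section{Variations with four levels}

In this section, $G$ is any group acting holomorphically, properly and cocompactly on a connected complex manifold $X$. We are given a homomorphism $\rho:G\to\PU(V,h)$ and a $\rho$-equivariant variation such that
\begin{itemize}
\item[(H1)] $V=H^0\oplus H^1\oplus H^2\oplus H^3$, where $H^0$ has rank one and $H^2$, $H^3$ may vanish;
\item[(H2)] $\theta:TX\to\Hom(H^0,H^1)$ is an isomorphism.
\end{itemize}
We give $TX$ the metric that makes the map in (H2) an isometry. Thus $|\theta_\xi e|=|\xi|\,|e|$ for $e\in H^0$. This metric is $G$-invariant, hence complete.

\subsection{A bound on the Higgs field}

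\begin{prop}\label{prop:schwarz}
For $\xi\in T_xX$ and $w\in H^2_x$ we have $|\theta_\xi w|\le|\xi|\,|w|$. Equivalently, $|\theta_\xi^*v|\le|\xi|\,|v|$ for $v\in H^3_x$.
\end{prop}

\begin{proof}
By cocompactness, $|\theta_\xi w|^2$ attains a maximum $\lambda$ over all points $x$ and unit vectors $\xi$, $w$. Suppose that $\lambda>1$, and fix $(x,\xi,w)$ attaining it. Put $v=\theta_\xi w/\sqrt\lambda$. Since $w$ is a top singular vector of $\theta_\xi:H^2_x\to H^3_x$, we have $\theta_\xi^*v=\sqrt\lambda\,w$. Choose a unit vector $e\in H^0_x$ and put
$$a=|\theta_\xi^2e|,\qquad b=|\theta_\xi^*w| .$$

Extend $\xi$, $w$ and $\langle\,\cdot\,,v\rangle$ to local holomorphic sections $\tilde\xi$, $\tilde w$ and $\varphi$ of $TX$, $H^2$ and $(H^3)^*$, whose covariant derivatives vanish at $x$. The function $f=\varphi(\theta_{\tilde\xi}\tilde w)$ is holomorphic, and
$$|f|^2\le\lambda\,|\tilde\xi|^2|\tilde w|^2|\varphi|^2,$$
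with equality at $x$. Since $\log|f|^2$ is pluriharmonic near $x$, we obtain at $x$
$$\partial_\xi\bar\partial_\xi\bigl(\log|\tilde\xi|^2+\log|\tilde w|^2+\log|\varphi|^2\bigr)\ge0 .$$

We evaluate the three terms with \eqref{eq:curv}. For the first we use $TX\cong(H^0)^*\otimes H^1$. The factor $(H^0)^*$ contributes $1$. The unit vector $\theta_\xi e\in H^1_x$ contributes $1-a^2$, because $\theta_\xi^*\theta_\xi e=e$. The second term is $b^2-\lambda$. The third is $-\lambda$, because $\theta_\xi v=0$ by (H1). Adding up,
\begin{equation}\label{eq:max}
b^2-a^2\ge2(\lambda-1)>0 .
\end{equation}

By (H2) there is a unit vector $\eta\in T_xX$ with $\theta_\xi^*w=b\,\theta_\eta e$. Since $\theta_\xi$ and $\theta_\eta$ commute,
$$\langle\theta_\eta\theta_\xi^2e,v\rangle
=\langle\theta_\xi^2\theta_\eta e,v\rangle
=\sqrt\lambda\,\langle\theta_\eta e,\theta_\xi^*w\rangle
=\sqrt\lambda\,b .$$
But $\theta_\xi^2e$ lies in $H^2_x$, so the definition of $\lambda$ bounds the left-hand side by $\sqrt\lambda\,a$. Hence $b\le a$, contradicting \eqref{eq:max}.
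\end{proof}

\begin{rem}\label{rem:five}
The bound is sharp. Take the tensor product of the standard rank two variations over a product of $k$ discs. Along the diagonal, the square of the norm of $\theta_\xi:H^2\to H^3$ is $3(k-2)/k$ for a unit vector $\xi$. This equals $1$ for $k=3$. It equals $3/2$ for $k=4$, so the bound fails for variations with five levels. A fifth level appears in $V_n$ when $n=10$.
\end{rem}

\subsection{A retraction of the symmetric space}

Let $\Sy$ be the set of maximal $h$-positive subspaces of $V$. It is the symmetric space of $\PU(V,h)$. For $x\in X$, put $E_x=H^0_x\oplus H^2_x\in\Sy$.

\begin{thm}\label{thm:torelli}
For every $E\in\Sy$ there is exactly one point $x=\pi(E)$ of $X$ such that
$$E\cap(H^0_x\oplus H^3_x)\ne0 .$$
The map $\pi:\Sy\to X$ is continuous and $G$-equivariant, and $\pi(E_x)=x$.
\end{thm}

\begin{proof}
By (H1) and (H2), the negative index of $h$ is $q=\dim X+\operatorname{rank}H^3$. Consider
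$$Z=\bigl\{(x,v)\ :\ v=v_0+v_3\in H^0_x\oplus H^3_x,\ \ |v_0|^2-|v_3|^2=1\bigr\}.$$
It is a connected manifold of real dimension $2q+1$, on which the circle acts freely by scaling $v$.

A real tangent vector to $Z$ consists of a vector $\xi+\bar\xi$ tangent to $X$ and of the $D$-derivatives $u_0\in H^0_x$, $u_3\in H^3_x$ of $v_0$, $v_3$. They are subject to $\operatorname{Re}\langle u_0,v_0\rangle=\operatorname{Re}\langle u_3,v_3\rangle$. The derivative of $v$ in the fixed space $V$ is
$$\dot v=u_0+\theta_\xi v_0+\theta_\xi^*v_3+u_3,$$
and the four terms have levels $0,1,2,3$.

Call the tangent vector \emph{horizontal} if $\langle u_0,v_0\rangle=\langle u_3,v_3\rangle$. Horizontal vectors are parametrized by $(\xi,u_3)$, so they form a distribution of real rank $2q$. They satisfy $|u_0|\le|u_3|\,|v_3|/|v_0|$. Together with Proposition \ref{prop:schwarz}, this gives
\begin{equation}\label{eq:spacelike}
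\begin{aligned}
-h(\dot v,\dot v)&=|\xi|^2|v_0|^2-|\theta_\xi^*v_3|^2+|u_3|^2-|u_0|^2\\
&\ge|\xi|^2+\frac{|u_3|^2}{1+|v_3|^2}.
\end{aligned}
\end{equation}

Fix $E\in\Sy$, and give its $h$-orthogonal complement $Q$ the Euclidean norm $\|\cdot\|^2=-h$. Let $\Phi:Z\to Q$ send $(x,v)$ to the component of $v$ in $Q$. Since $h$ is positive on $E$, the derivative of $\Phi$ satisfies $\|\dot\Phi\|^2\ge-h(\dot v,\dot v)$. By \eqref{eq:spacelike}, $d\Phi$ is injective on each horizontal space. By dimension it maps that space isomorphically onto $Q$.

Every segment in $Q$ starting at $\Phi(z)$ has a horizontal lift starting at $z$, defined along the whole segment. Indeed, \eqref{eq:spacelike} bounds both the speed of $x$ and the growth rate of $\operatorname{arsinh}|v_3|$ along a lift. As $X$ is complete, the lift stays in a compact subset of $Z$.

Lifting the segment from $\Phi(z)$ to $0$ therefore defines a continuous retraction of $Z$ onto $\Phi^{-1}(0)$. So $\Phi^{-1}(0)$ is nonempty and connected. It is a one-dimensional manifold with a free circle action, hence a single orbit. Every nonzero vector of $E\cap(H^0_x\oplus H^3_x)$ is positive, and gives a point of $\Phi^{-1}(0)$ after rescaling. This proves that $\pi(E)$ exists and is unique.

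The map $\Phi$ is a submersion and depends smoothly on $E$. The implicit function theorem and uniqueness show that $\pi$ is continuous. Equivariance and the identity $\pi(E_x)=x$ also follow from uniqueness.
\end{proof}

\begin{cor}\label{cor:torelli}
\hfill
\begin{itemize}
\item[(i)] The map $x\mapsto H^0_x$ from $X$ to $\mathbb P(V)$ is injective. In particular $\ker\rho$ acts trivially on $X$.
\item[(ii)] The group $\rho(G)$ is discrete, and $X$ is contractible.
\item[(iii)] The fixed set in $X$ of a finite subgroup of $G$ is connected.
\end{itemize}
\end{cor}

\begin{proof}
If $H^0_y=H^0_x$, then $H^0_y\subset E_x$, so $y=\pi(E_x)=x$. This gives (i).

The action of $G$ on $\Sy$ is proper, because $\Sy$ maps equivariantly to $X$. Moreover $X$ is a retract of the contractible space $\Sy$. This gives (ii).

If a finite subgroup $A$ fixes $x$, it fixes $E_x$. Hence $X^A=\pi(\Sy^A)$. The set $\Sy^A$ is geodesically convex, which gives (iii).
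\end{proof}

\section{Faithfulness and leakage}

Let $6\le n\le9$. By Lemmas \ref{lem:X} and \ref{lem:levels} and Proposition \ref{prop:KS}, the previous section applies to $G=\Mod_n/N_n$ and $X=X_n$.

\subsection{Kernel and image}

Let $\Lambda_n\subset\PU(V_n,h)$ be the image of the unitary group of the $\Z[\zeta]$-lattice in (F4). The form is definite at the other place of $\Q(\sqrt5)$, so $\Lambda_n$ is a cocompact arithmetic lattice in $\PU(p,q)$.

\begin{thm}\label{thm:kernel}
For $6\le n\le9$, the kernel of $\rho_n$ is $N_n$. The group $\rho_n(\PMod_n)$ is Zariski dense in $\PU(p,q)$ and has infinite index in $\Lambda_n$.
\end{thm}

\begin{proof}
The kernel is the same for all Galois conjugates. It acts trivially on $X_n$ by Corollary \ref{cor:torelli}, so it equals $N_n$ by Lemma \ref{lem:X}.

Zariski density follows from (F4) by Galois conjugation. By Selberg's lemma, $\rho_n(\PMod_n)$ has a torsion-free subgroup $\Gamma$ of finite index. It acts freely and cocompactly on the contractible manifold $X_n$, so its cohomological dimension is $2(n-3)$. If $\Gamma$ had finite index in $\Lambda_n$, this dimension would be $\dim_{\mathbb R}\Sy=2pq$. But $pq=6,16,42,110$ for $n=6,7,8,9$.
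\end{proof}

\subsection{Stabilizers and gates}

\begin{prop}\label{prop:stab}
Let $6\le n\le9$ and let $\mu$ be a multicurve. For any choice of the root $\zeta$, the stabilizer of $V(\mu,\emptyset)$ in $\Mod_n$ is $N_n\cdot\Stab(\mu)$.
\end{prop}

\begin{proof}
The statement is invariant under Galois conjugation, so we keep our choice of $\zeta$. The group $N_n\cdot\Stab(\mu)$ preserves $V(\mu,\emptyset)$ by (F1). For the converse, we show that
\begin{equation}\label{eq:locus}
X_\mu=\{x\in X_n\ :\ H^0_x\subset V(\mu,\emptyset)\}.
\end{equation}

Along the connected set $X_\mu$, the line $H^0_x$ stays in a single space $V(\mu,c)$. Evaluating at $x_P$ with $P\supset\mu$ gives $c=\emptyset$, by Lemma \ref{lem:levels}.

Conversely, suppose that $H^0_x\subset V(\mu,\emptyset)$. For $\gamma\in\mu$ we have $H^0_{T_\gamma x}=t_\gamma H^0_x=H^0_x$. By Corollary \ref{cor:torelli}(i), $x$ is fixed by $A_\mu$. The fixed set of $A_\mu$ is connected by Corollary \ref{cor:torelli}(iii), so it equals $X_\mu$ by Lemma \ref{lem:X}(ii). This proves \eqref{eq:locus}.

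A mapping class preserving $V(\mu,\emptyset)$ therefore preserves $X_\mu$. It lies in $N_n\cdot\Stab(\mu)$ by Lemma \ref{lem:X}(ii).
\end{proof}

We now return to the unitary theory. A qubit is a copy of $V_4$, formed either by four anyons of total charge $\mathbf 1$ or by three anyons of total charge $\tau$. We consider the following computational subspaces.
\begin{itemize}
\item[(a)] \emph{Two four-anyon qubits.} Here $n=8$, the multicurve $\mu=\{\gamma\}$ separates the two groups, and the subspace is $V(\mu,\mu)\cong V_4\otimes V_4$.
\item[(b)] \emph{Three three-anyon qubits of total charge $\mathbf 1$.} Here $n=9$, the multicurve $\mu$ consists of the curves around the three groups, and the subspace is $V(\mu,\emptyset)\cong V_4^{\otimes3}$.
\item[(c)] \emph{Two three-anyon qubits of total charge $\mathbf 1$ or $\tau$.} Here $n=6$ or $7$, the multicurve $\mu$ consists of the curves around the two groups, which coincide for $n=6$, and the subspace is $V(\mu,\emptyset)\cong V_4\otimes V_4$.
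\end{itemize}
A gate is \emph{non-entangling} if it is a tensor product of one-qubit gates composed with a permutation of the qubits.

\begin{thm}
In each of the encodings \textup{(a)}, \textup{(b)} and \textup{(c)}, every braid that preserves the computational subspace acts on it by a non-entangling gate.
\end{thm}

\begin{proof}
Let $f\in\Mod_n$ be the image of such a braid. In cases (b) and (c), it preserves $V(\mu,\emptyset)$ by assumption. In case (a), $V(\mu,\emptyset)$ is the orthogonal complement of the computational subspace, so $f$ preserves it by unitarity.

By Proposition \ref{prop:stab}, we have $\rho_n(f)=\rho_n(g)$ for some $g\in\Stab(\mu)$. By (F2), $g$ acts on the computational subspace by permuting the factors $V_4$ and applying an operator to each of them.
\end{proof}

\end{document}
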